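\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,latexsym,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Hecke characters over varying number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\chi$ be a unitary Hecke character, possibly of infinite order, of a number field of degree $d$ and discriminant $D$. Suppose that its conductor is cube-free of norm $Q$. We prove Burgess's inequality for $\chi$, uniformly in the field, for sums over ideals of norm exceeding $D^{1/2}Q^{1/4}$. For bounded archimedean parameters this gives
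\begin{align*}
L\left(\tfrac12,\chi\right)\ll_{d,\eps} D^{1/4+\eps}\,Q^{1/4-1/(16d)+\eps}.
\end{align*}
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

Burgess's inequality \cite{Bu} gives cancellation in a character sum of cube-free modulus $q$ once its length exceeds $q^{1/4+\eps}$. In this note we prove the analogous bound over a number field which varies together with the character. The point is that the discriminant enters with the same exponent as in the convexity bound.

Let $F$ be a number field of degree $d$, with ring of integers $\cO$ and absolute discriminant $D$. Let $\chi$ be a primitive unitary Hecke character of conductor $\ff$. For $\alpha$ prime to $\ff$ we have $\chi((\alpha))=\chi_\ff(\alpha)\chi_\infty(\alpha)$, where $\chi_\ff$ is a primitive character of $(\cO/\ff)^\times$ and
$$
\chi_\infty(x)=\prod_{v|\infty}(x_v/|x_v|)^{k_v}|x_v|^{it_v}.
$$
Put $T=1+\sum_v(|k_v|+|t_v|)$. Write $\ff=\ff_1\ff_2$, where $\ff_1$ collects the prime powers $\fp^e\|\ff$ with $e\leq 2$. Set $Q_i=\N\ff_i$ and $Q=Q_1Q_2$.

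\begin{thm}
\label{mthm}
Let $r\geq\max\{d,2\}$ be an integer and let $X\geq 1/2$. Let $W$ be a $C^1$ function supported in $[1,2]$ with $|W|,|W'|\leq 1$. Then
\begin{align}
\label{main-bound}
&\sum_{\mathcal{C}}\Bigl|\sum_{\fb\in\mathcal{C}}\chi(\fb)W\Bigl(\frac{\N\fb}{X}\Bigr)\Bigr|\\
\nonumber &\qquad\ll T(DQX)^\eps\Bigl\{X^{1-\frac1r}D^{\frac1{2r}}Q_1^{\frac{r+d}{4r^2}}Q_2^{\frac1r}+XQ_1^{-\frac{r-d}{4r^2}}\Bigr\},
\end{align}
where $\mathcal{C}$ runs over the ideal classes and $\fb$ over integral ideals. The implied constant depends only on $d$, $r$ and $\eps$.
\end{thm}

Taking $r$ large, we save a power of $Q_1$ as soon as $X\geq D^{1/2}Q_1^{1/4+\eta}Q_2$. For $d=1$ the first term is Burgess's. The choice $r=2d$ leads to the next result.

\begin{thm}
\label{lthm}
We have
$$
L\left(\tfrac12,\chi\right)\ll_{d,\eps}T^{d+1}(DQ)^{1/4+\eps}\,Q_1^{-1/(16d)}Q_2^{1/(4d)}.
$$
\end{thm}

For cube-free $\ff$ and bounded $T$, this is subconvex in the full conductor $DQ$ whenever $Q$ exceeds an arbitrarily small fixed power of $D$. A Galois extension always contains a cyclic layer with that much ramification, and so we get a bound in the discriminant aspect.

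\begin{thm}
\label{gthm}
Fix a number field $k$ and a unitary Hecke character $\psi$ of $k$. Let $K/k$ be Galois of degree $m\geq2$, and let $n=[K:\mathbb{Q}]$. Then
$$
L\left(\tfrac12,\psi\circ\N_{K/k}\right)\ll_{k,\psi,m,\eps}D_K^{\frac14-\frac{1}{8n(m-1)}+\eps}.
$$
\end{thm}

The Galois group need not be solvable. The theorem applies, for instance, to the $L$-function of a fixed CM elliptic curve over Galois extensions of its CM field.

Burgess's method was carried over to a fixed number field by Hinz \cite{Hi}. Subconvex bounds for Hecke characters are due to S\"ohne \cite{So}, Michel and Venkatesh \cite{MV}, Wu \cite{Wu} and Yang \cite{Ya}. Yang obtains the exponent $3/16$, which is better than ours in the $Q$ aspect when $d\geq 2$. In these works the field is fixed, or the implied constant is polynomial in $D$, so they do not cover conductors that are a small power of $D$.

For characters of finite order much more has been announced this year. A zero-free half-plane for Dirichlet $L$-functions is given in \cite{OA}, and one for finite-order Hecke $L$-functions over any number field in \cite{Li}. The Riemann hypothesis for Dedekind zeta functions is claimed in \cite{ERH}. Granting these preprints, our theorems are superseded for characters of finite order, and their new content concerns characters of infinite order. We use none of these preprints. We also fall short of the full discriminant-aspect problem, since Theorem~\ref{lthm} saves nothing when $Q\leq D^\eps$.

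The proof applies Burgess's shift to each ideal lattice separately. The count of ratios in Section~\ref{ratios} is Konyagin's argument with successive minima \cite{Ko}, which sharpened a bound of Chang \cite{Ch} and was developed further in \cite{Ke} and \cite{AS}. Bounding the measure of skew ideal lattices by Hecke's unfolding is familiar from \cite{ELMV}. What we add is that these arguments can be run on an arbitrary ideal lattice, to a composite modulus, with no loss in $D$.

We begin by passing from ideals to lattices. Let $V=F\otimes\mathbb{R}$. Put $|x|^2=\sum_\sigma|\sigma x|^2$ and $\N x=\prod_\sigma|\sigma x|$, where $\sigma$ runs over the $d$ embeddings. Let
$$
U=\Bigl\{u\in\prod_{v|\infty}\mathbb{R}_{>0}:\ \N u=1\Bigr\},\qquad \langle x\rangle=(\N x)^{-1/d}(|x_v|)_v\in U.
$$
We fix a Haar measure on $U$ depending only on the signature. Let $\Omega$ be the group of pairs $(\fa,u)$, with $\fa$ a fractional ideal and $u\in U$, modulo the pairs $((\gamma),\langle\gamma\rangle^{-1})$ for $\gamma\in F^\times$. It is a compact group, made up of one copy of $U/\langle\cO^\times\rangle$ for each ideal class. Let $\mu$ be the resulting Haar measure. A point of $\Omega$ determines, up to isometry, the $\cO$-stable lattice
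$$
\Lambda(\fa,u)=(D^{1/2}\N\fa)^{-1/d}u\fa\subset V
$$
of covolume one.

Factor $\chi_\ff=\chi_1\chi_2$ according to $\ff=\ff_1\ff_2$, and extend these characters by zero. Define $R$ by
$$
X=D^{1/2}Q_2R^d,
$$
and set
\begin{align}
\label{def-s}
\cS(\Lambda)=\sup\Bigl|\sum_{x\in\Lambda}\chi_1(\iota x)\,\Phi\Bigl(\frac{x+x_0}{R}\Bigr)\Bigr|.
\end{align}
The supremum is over all $x_0\in V$, all $\cO$-linear surjections $\iota:\Lambda\to\cO/\ff_1$, and all $C^1$ functions $\Phi$ supported in $|x|\leq c_0$ with $|\Phi|,|\nabla\Phi|\leq1$. Here $c_0$ is a large constant depending on $d$. Note that $\iota$ has kernel $\ff_1\Lambda$.

Fix $\varphi\in C_c^\infty(U)$ of integral one. Given a class $\mathcal{C}$, choose $\fa$ prime to $\ff$ in the inverse class, and write $\fb=\alpha\fa^{-1}$. Unfolding the units, of which $w$ are roots of unity, we see that the inner sum in \eqref{main-bound} equals
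$$
\frac{\bar\chi(\fa)}{w}\int_{U/\langle\cO^\times\rangle}\ \sum_{0\neq\alpha\in\fa}\chi_\ff(\alpha)\chi_\infty(\alpha)W\Bigl(\frac{\N\alpha}{X\N\fa}\Bigr)\varphi(u\langle\alpha\rangle)\,\mathrm{d}u.
$$
Up to a unimodular factor independent of $\alpha$, the weight attached to $\chi_\ff(\alpha)$ is the value of $\chi_\infty(x)W(\N x)\varphi(\langle x\rangle)$ at $x=u\alpha/(X\N\fa)^{1/d}$. This function is bounded, has bounded support, and has gradient $O(T)$. Now write $\alpha=a+\alpha'$, where $\alpha'\in\ff_2\fa$ and $a\in\ff_1\fa$ runs over representatives for $\fa/\ff_2\fa$. Then $\chi_\ff(\alpha)=\chi_2(a)\chi_1(\alpha')$. So the sum over $\alpha'$ is $O(T\cS(\Lambda(\ff_2\fa,u)))$, and the left side of \eqref{main-bound} is
\begin{align}
\label{unfold}
\ll TQ_2\int_\Omega\cS(\Lambda)\,\mathrm{d}\mu.
\end{align}

Let $\Lambda^*$ denote the dual of $\Lambda$ for the trace form. It is isometric to the Euclidean dual. Let $Y=Y(\Lambda)\geq1$ be the least number such that
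\begin{align}
\label{def-y}
\lambda_1(\Gamma)\geq\mathrm{covol}(\Gamma)^{1/d}/Y\quad\text{for}\quad\Gamma=\fd\Lambda,\ (\fd\Lambda)^*\quad\text{and all}\quad\fd|\ff_1,
\end{align}
where $\lambda_1$ is the length of a shortest non-zero vector. Finally set
\begin{align}
\label{params}
H=Q_1^{\frac1{2r}},\quad R_0=\min\bigl\{R,Q_1^{\frac1{2d}}\bigr\},\quad\rho=\frac{R_0}{H},\quad\Delta=\Bigl(\frac{Q_1^{1/2}}{(R_0\rho)^d}\Bigr)^{\frac1{2r}}.
\end{align}
Theorem~\ref{mthm} rests on two propositions.

\begin{proposition}
\label{prop1}
Suppose that $Q_1$ is large in terms of $d$, $r$ and $\eps$, that $\rho\geq Q_1^\eps$, and that $Y\leq\rho^{1/(2d)}$. Then
$$
\cS(\Lambda)\ll Q_1^\eps R^d\,\Delta\,Y^{d/r}.
$$
\end{proposition}

\begin{proposition}
\label{prop2}
For $Z\geq1$ we have
$$
\mu\{Y\geq Z\}\ll (DQ)^\eps D^{1/2}Z^{-d}.
$$
If $R\geq1$, then every $\Lambda$ satisfies $\cS(\Lambda)\ll R(R+Y)^{d-1}$.
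\end{proposition}

To deduce the theorem, observe that $\Delta=Q_1^{(r+d)/4r^2}R_0^{-d/r}$. So $X\Delta$ is the larger of the two terms in braces in \eqref{main-bound}. There are $O(X^{1+\eps})$ ideals of norm at most $2X$, and hence we may assume that $Q_1$ is large and $\Delta\leq Q_1^{-\eps}$. Since $R_0^d\leq Q_1^{1/2}$ we have $\Delta^{2r}\geq\rho^{-d}$. As $r\geq d$, this gives
$$
\rho^{-1/2}\leq\Delta\leq Q_1^{-\eps}.
$$
In particular $R\geq\rho\geq Q_1^\eps$. Put $Y_0=\rho^{1/(2d)}\leq R$, and split \eqref{unfold} into dyadic ranges of $Y$. Since $r\geq 2$, the two propositions give
$$
\int_{Y\leq Y_0}\cS(\Lambda)\,\mathrm{d}\mu\ll (DQ)^\eps D^{1/2}R^d\Delta.
$$
For the remaining lattices Proposition~\ref{prop2} gives
$$
\int_{Y>Y_0}\cS(\Lambda)\,\mathrm{d}\mu\ll (DQ)^\eps D^{1/2}\sum_{Z=2^jY_0}\frac{R^d+RZ^{d-1}}{Z^d}\ll (DQ)^\eps D^{1/2}R^d\rho^{-1/2}.
$$
So \eqref{unfold} is $O(T(DQ)^\eps X\Delta)$, which proves Theorem~\ref{mthm}. Theorems~\ref{lthm} and \ref{gthm} are deduced in Section~\ref{fe}.

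\medskip
\textbf{Notation:} Unless otherwise indicated, implied constants depend only on $d$, $r$ and $\eps$. The value of $\eps$ in an upper bound may change from line to line. We often use that $\ff_1$ has $O(Q_1^\eps)$ divisors, and that a fixed constant raised to the number of its prime factors is $O(Q_1^\eps)$.

\section{Outline of the proof}

This section is only a sketch. Suppose that $\ff$ is prime and that $X=(DQ)^{1/2}$, the length which occurs at the central point. The group $\Omega$ has mass about $D^{1/2}$, and each of its points contributes a sum over about $Q^{1/2}$ lattice points. We save nothing in the integral over $\Omega$. All the cancellation comes from a single lattice, where $D$ is no longer visible.

Over a fixed field one shifts $x$ by $by$, with $b$ a small element of $\cO$. For a varying field $\cO$ may have no small elements outside $\mathbb{Z}$. So we take $b\in\mathbb{Z}$, $1\leq b\leq H$, and let $y$ run over the vectors of $\Lambda$ of length at most $R/H$. This leads to
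$$
\sum_{z\bmod\ff}\nu(z)\Bigl|\sum_{b\leq H}\chi_\ff(z+b)\Bigr|,
$$
where $\nu(z)$ counts the pairs $(x,y)$ with ratio $z$. By Weil's bound the inner sum has cancellation for all but about $Q^{1/2}$ values of $z$, provided that $H^r=Q^{1/2}$. There are $Q/H^d$ pairs $(x,y)$. If their ratios are essentially distinct, H\"older's inequality saves $(Q^{1/2}/H^d)^{1/2r}$. For $r=2d$ this is $Q^{1/(16d)}$.

We have no control of the multiplication table of $\cO$, so the ratios cannot be counted with the divisor bound. Konyagin's argument needs only that certain lattices have no unusually short vector. This is the content of Proposition~\ref{prop1}. Those lattices are again ideal lattices, and few ideal lattices have a short vector because there are few ideals of small norm. This is the content of Proposition~\ref{prop2}.

\section{The skew lattices}

We recall some standard facts from the geometry of numbers (see \cite{Ca} and \cite{Sc}). Let $\Gamma\subset\mathbb{R}^k$ be a lattice with successive minima $\lambda_i$, and let $\lambda_i^*$ be those of its dual. Then
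\begin{align}
\label{mink}
\lambda_1\cdots\lambda_k\asymp\mathrm{covol}(\Gamma),\qquad\lambda_i\lambda^*_{k+1-i}\asymp1.
\end{align}
For any ball $B$ of radius $t$ we have
\begin{align}
\label{upper}
|\Gamma\cap B|\ll\prod_{i=1}^k(1+t/\lambda_i).
\end{align}
If $B$ is centred at the origin, then
\begin{align}
\label{asymp}
|\Gamma\cap B|=\frac{\mathrm{vol}(B)}{\mathrm{covol}(\Gamma)}+O\bigl((1+t/\lambda_1)^{k-1}\bigr).
\end{align}
The constants depend only on $k$.

\begin{lem}
\label{siegel}
For $Z\gg1$ we have $\mu\{\lambda_1(\Lambda)\leq1/Z\}\ll D^{1/2+\eps}Z^{-d}$.
\end{lem}

\begin{proof}
Put $B=D^{1/2}Z^{-d}$. A non-zero $\alpha\in\fa$ gives an integral ideal $\fb=\alpha\fa^{-1}$ and a vector of $\Lambda(\fa,u)$ of length $(\N\fb/D^{1/2})^{1/d}|u\langle\alpha\rangle|$. This length is at most $1/Z$ exactly when
$$
|u\langle\alpha\rangle|\leq(B/\N\fb)^{1/d}.
$$
Every element of $U$ has length at least one, so this forces $\N\fb\leq B$. It also confines $u\langle\alpha\rangle$ to a set of measure $O((1+\log B)^{d-1})$. We integrate the number of such $\alpha$ over $\Omega$ and unfold the units. Since $w\ll1$, the measure in question is
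$$
\ll\sum_{\N\fb\leq B}(1+\log B)^{d-1}.
$$
There are at most $\tau_d(j)$ ideals of norm $j$, and the lemma follows.
\end{proof}

By Minkowski's theorem $\lambda_1(\Lambda)\ll1$ for every $\Lambda$. So the lemma also gives $\mu(\Omega)\ll D^{1/2+\eps}$.

Let $\mathfrak{D}$ be the different. If $\Lambda=\Lambda(\fa,u)$, then $\fd\Lambda$ and $(\fd\Lambda)^*$, rescaled to covolume one, are
$$
\Lambda(\fd\fa,u)\qquad\text{and}\qquad\Lambda((\fd\fa\mathfrak{D})^{-1},u^{-1}).
$$
Translation and inversion preserve $\mu$. Summing Lemma~\ref{siegel} over $\fd|\ff_1$, we obtain the first assertion of Proposition~\ref{prop2}.

For the second, note that $\lambda_1(\Lambda)\ll1$, and that $\lambda_d(\Lambda)\ll Y$ by \eqref{mink} and \eqref{def-y}. Hence for $t\geq1$ and any ball $B$ of radius $O(t)$,
\begin{align}
\label{triv}
|\Lambda\cap B|\ll\prod_i(1+t/\lambda_i)\asymp\prod_i(\lambda_i+t)\ll t(t+Y)^{d-1}.
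\end{align}
Taking $t=R$ completes the proof of Proposition~\ref{prop2}.

\section{Counting ratios}
\label{ratios}

From here to the end of Section~\ref{shift} we assume the hypotheses of Proposition~\ref{prop1}, and we fix $\iota$. Let $\mathcal{A}$ be the set of points of $\Lambda$ in some ball of radius $R_0$. Let
$$
\mathcal{B}=\{y\in\Lambda:\ |y|\leq\rho,\ \iota y\in(\cO/\ff_1)^\times\}.
$$
For $z\in\cO/\ff_1$ put
$$
\nu(z)=|\{(x,y)\in\mathcal{A}\times\mathcal{B}:\ \iota x=z\,\iota y\}|.
$$
Since $Y\leq\rho\leq R_0$, the bound \eqref{triv} gives
\begin{align}
\label{first-mom}
\sum_z\nu(z)=|\mathcal{A}||\mathcal{B}|\ll(R_0\rho)^d.
\end{align}

\begin{lem}
\label{b-size}
We have $|\mathcal{B}|\gg Q_1^{-\eps}\rho^d$.
\end{lem}

\begin{proof}
The residue $\iota y$ is a unit exactly when $y\notin\fp\Lambda$ for all $\fp|\ff_1$. We use M\"obius inversion and apply \eqref{asymp} to each $\fd\Lambda$, noting that $\lambda_1(\fd\Lambda)\geq1/Y$. With $v_d$ the volume of the unit ball, this gives
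$$
|\mathcal{B}|=v_d\rho^d\prod_{\fp|\ff_1}\Bigl(1-\frac1{\N\fp}\Bigr)+O\bigl(Q_1^{\eps/8}(\rho Y)^{d-1}\bigr).
$$
The product is $\gg Q_1^{-\eps/8}$. Also $(\rho Y)^{d-1}\leq\rho^{d-1/2}\leq\rho^dQ_1^{-\eps/2}$. As $Q_1$ is large, the main term dominates.
\end{proof}

Put $\Lambda'=(\ff_1\Lambda)^*=\ff_1^{-1}\Lambda^*$. This lattice has covolume $1/Q_1$.

\begin{lem}
\label{short}
Let $\Gamma$ be $\Lambda$ or $\Lambda'$. Suppose that $0<b\leq a<\lambda_1(\ff_1\Gamma)$. Then the number of $z\in\cO/\ff_1$ for which there is a non-zero $(x,y)\in\Gamma^2$ with
$$
x-zy\in\ff_1\Gamma,\qquad|x|\leq a,\qquad|y|\leq b
$$
is $O\bigl(Q_1^\eps Y^{2d}(ab)^d/\mathrm{covol}(\Gamma)^2\bigr)$.
\end{lem}

\begin{proof}
The hypothesis on $a$ forces $y\neq0$. Let $\fd$ be the largest divisor of $\ff_1$ with $y\in\fd\Gamma$. Then $x\in\fd\Gamma$ as well. The pair $(x,y)$ determines $z$ modulo $\ff_1\fd^{-1}$, which leaves $\N\fd$ values of $z$.

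We have $\fd\Lambda'=(\ff_1\fd^{-1}\Lambda)^*$, so in both cases $\fd\Gamma$ is one of the lattices in \eqref{def-y}. Since $y$ is a non-zero vector of $\fd\Gamma$, we have $\lambda_1(\fd\Gamma)\leq b\leq a$. By \eqref{upper} the number of pairs belonging to a given $\fd$ is therefore
$$
\ll\frac{(ab)^d}{\lambda_1(\fd\Gamma)^{2d}}\leq\frac{Y^{2d}(ab)^d}{\N\fd^2\,\mathrm{covol}(\Gamma)^2}.
$$
Multiplying by $\N\fd$ and summing over $\fd$ gives the lemma.
\end{proof}

\begin{lem}
\label{energy}
We have
$$
\sum_{z\bmod\ff_1}\nu(z)^2\ll Q_1^\eps Y^{2d}(R_0\rho)^d.
$$
\end{lem}

\begin{proof}
Consider the lattice
$$
\Gamma_z=\{(x/R_0,\,y/\rho):\ x,y\in\Lambda,\ x-zy\in\ff_1\Lambda\}\subset V^2.
$$
Its covolume is $\kappa=Q_1/(R_0\rho)^d\geq1$. Let $\sigma_1\leq\dots\leq\sigma_{2d}$ be its successive minima, and let $s$ be the number of them which are at most one. The pairs counted by $\nu(z)$ give points of $\Gamma_z$ in a ball of radius $2$. So \eqref{upper} and \eqref{mink} yield
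\begin{align}
\label{nu-bd}
\nu(z)\ll\prod_{i\leq s}\sigma_i^{-1}\asymp\kappa^{-1}\prod_{i>s}\sigma_i.
\end{align}
If $s=0$ or $s=2d$ then $\nu(z)\ll1$. By \eqref{first-mom} these $z$ make an acceptable contribution.

Next suppose that $1\leq s\leq d$. Then $\nu(z)\ll\sigma_1^{-d}$, and $1/(YR_0)\leq\sigma_1\leq1$. So there are $O(\log Q_1)$ dyadic ranges $t/2<\sigma_1\leq t$ to consider, with $t\leq1$. We have
$$
\lambda_1(\ff_1\Lambda)\geq Q_1^{1/d}/Y>Q_1^{1/(2d)}\geq R_0.
$$
Hence Lemma~\ref{short} applies with $\Gamma=\Lambda$, $a=tR_0$ and $b=t\rho$. It shows that each range contains $O(Q_1^\eps(tY)^{2d}(R_0\rho)^d)$ values of $z$. For these $\nu(z)^2\ll t^{-2d}$, as required.

Finally suppose that $d<s<2d$. Let $\sigma^*$ be the first minimum of the dual lattice
$$
\Gamma_z^*=\{(R_0\xi,\,\rho\eta):\ \xi,\eta\in\Lambda',\ \eta+z\xi\in\ff_1\Lambda'\}.
$$
By \eqref{mink} we have $\sigma^*\asymp1/\sigma_{2d}<1$. The second expression in \eqref{nu-bd} gives $\nu(z)\ll\kappa^{-1}(\sigma^*)^{-d}$. Since $\sigma^*\geq\rho\lambda_1(\Lambda')\geq Q_1^{-1/d}$, there are again $O(\log Q_1)$ dyadic ranges $t/2<\sigma^*\leq t$, now with $t\ll1$. As $\rho$ is large and $Y\leq\rho^{1/2}$, we have
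$$
\lambda_1(\ff_1\Lambda')=\lambda_1(\Lambda^*)\geq1/Y>t/\rho.
$$
We apply Lemma~\ref{short} with $\Gamma=\Lambda'$, $(x,y)=(\eta,-\xi)$, $a=t/\rho$ and $b=t/R_0$. The number of $z$ in each range is
$$
\ll Q_1^\eps(tY)^{2d}\frac{Q_1^2}{(R_0\rho)^d}=Q_1^\eps(tY)^{2d}\kappa^2(R_0\rho)^d.
$$
For these $\nu(z)^2\ll\kappa^{-2}t^{-2d}$, and the lemma follows.
\end{proof}

\section{The complete sums}

For $0\leq h\leq H$ put
$$
C_h(z)=\sum_{1\leq b\leq h}\chi_1(z+b),\qquad b\in\mathbb{Z}.
$$
The next lemma needs some care, because a coincidence among the $b$'s modulo one rational prime affects all the primes of $F$ above it.

\begin{lem}
\label{moment}
We have
$$
\sum_{z\bmod\ff_1}|C_h(z)|^{2r}\ll Q_1^{1/2+\eps}H^{2r}.
$$
\end{lem}

\begin{proof}
Expanding, we get a sum over $\mathbf{b}=(b_1,\dots,b_{2r})\in[1,h]^{2r}$ of the complete sums
$$
\mathfrak{C}(\mathbf{b})=\sum_{z\bmod\ff_1}\ \prod_{i\leq r}\chi_1(z+b_i)\prod_{i>r}\bar\chi_1(z+b_i).
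$$
These factor over the prime powers $\fp^e\|\ff_1$. Call a rational prime $p|Q_1$ \emph{bad} for $\mathbf{b}$ if each $b_i$ is congruent modulo $p$ to some $b_j$ with $j\neq i$.

Suppose that $p$ is not bad and that $\fp|p$. Then
$$
f(z)=\prod_{i\leq r}(z+b_i)\prod_{i>r}(z+b_i)^{-1}
$$
has a simple zero or a simple pole modulo $\fp$. If $e=1$, the local character is non-trivial, and Weil's bound \cite[Theorem~11.23]{IK} shows that the local sum is $O(\N\fp^{1/2})$.

If $e=2$, write $z=z_0+x$ with $x\in\fp/\fp^2$, where all the $z_0+b_i$ are units. Then
$$
f(z)\equiv f(z_0)\bigl(1+xf'(z_0)/f(z_0)\bigr)\bmod\fp^2.
$$
By primitivity the sum over $x$ vanishes unless $f'(z_0)/f(z_0)\equiv0\bmod\fp$. The function $f'/f$ has a pole modulo $\fp$, so it is non-zero and has fewer than $2r$ zeros. The local sum is thus $O(\N\fp)$. In both cases it is $O(\N\fp^{e/2})$.

Let $m$ be the product of the bad primes. The part of $\ff_1$ above a rational prime $p$ has norm at most $p^{2d}$. We bound the local sums above $m$ trivially. Since $Q_1^{1/2}=H^r$ and $d\leq r$, we obtain
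\begin{align}
\label{c-bd}
\mathfrak{C}(\mathbf{b})\ll Q_1^{1/2+\eps}\min\{m^d,Q_1^{1/2}\}\leq Q_1^{1/2+\eps}\min\{m,H\}^r.
\end{align}

It remains to count the $\mathbf{b}$ belonging to a given $m$. For each $p|m$, fix the partition of $\{1,\dots,2r\}$ given by congruence of the $b_i$ modulo $p$. There are $O(Q_1^\eps)$ choices in all. None of these partitions has a singleton, so in each of them at least $r$ indices are not the least member of their block. Let $m_j$ be the product of the $p|m$ for which $j$ is such an index. Then $m_j|m$ and $\prod_jm_j\geq m^r$. Once $b_1,\dots,b_{j-1}$ are chosen, $b_j$ is determined modulo $m_j$. So the number of $\mathbf{b}$ is at most
$$
\prod_j(1+H/m_j)\ll H^{2r}\prod_j\min\{m_j,H\}^{-1}.
$$
Choose $0<\theta\leq1$ with $m^\theta=\min\{m,H\}$. Then $\min\{m_j,H\}\geq m_j^\theta$, and the last expression is at most $H^{2r}\min\{m,H\}^{-r}$. We combine this with \eqref{c-bd} and sum over $m|Q_1$. The lemma follows.
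\end{proof}

\section{Shifting and H\"older}
\label{shift}

We now prove Proposition~\ref{prop1}. Let $S$ be one of the sums in \eqref{def-s}. Replace $x$ by $x+by$, and average over $y\in\mathcal{B}$ and $1\leq b\leq H$. Writing $z=\iota x/\iota y$, we get
$$
S=\frac{1}{|\mathcal{B}|\lfloor H\rfloor}\sum_{y\in\mathcal{B}}\chi_1(\iota y)\sum_{x\in\Lambda}\ \sum_{1\leq b\leq H}\chi_1(z+b)\,\Phi\Bigl(\frac{x+by+x_0}{R}\Bigr).
$$
Since $|by|\leq R_0\leq R$, the vector $x$ is confined to a ball of radius $O(R)$. We cover this by $O((R/R_0)^d)$ balls of radius $R_0$.

As a function of $b$, the weight is bounded by one and its derivative by $\rho/R\leq1/H$. By partial summation the sum over $b$ is at most
$$
|C_H(z)|+\frac1H\int_0^H|C_h(z)|\,\mathrm{d}h.
$$
It follows that
$$
S\ll\Bigl(\frac{R}{R_0}\Bigr)^d\frac{1}{|\mathcal{B}|H}\ \sup_{\mathcal{A},\,h}\sum_{z\bmod\ff_1}\nu(z)|C_h(z)|.
$$
By H\"older's inequality the last sum is at most
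$$
\Bigl(\sum_z\nu(z)\Bigr)^{1-\frac1r}\Bigl(\sum_z\nu(z)^2\Bigr)^{\frac1{2r}}\Bigl(\sum_z|C_h(z)|^{2r}\Bigr)^{\frac1{2r}}.
$$
By \eqref{first-mom} and Lemmas~\ref{energy} and \ref{moment}, this is
$$
\ll Q_1^\eps\,(R_0\rho)^{d-\frac{d}{2r}}\,Y^{d/r}\,Q_1^{\frac1{4r}}H=Q_1^\eps(R_0\rho)^d\,\Delta\,Y^{d/r}H.
$$
Inserting the lower bound of Lemma~\ref{b-size} gives $S\ll Q_1^\eps R^d\Delta Y^{d/r}$. This proves Proposition~\ref{prop1}.

\section{Applying the functional equation}
\label{fe}

\begin{proof}[Proof of Theorem~\ref{lthm}]
If $Q=1$ the assertion follows from the convexity bound \cite{Ra}. Otherwise $L(s,\chi)$ is entire. It has degree $d$ and conductor $DQ$, and its archimedean conductor is $O(T^d)$.

Put $X_0=(DQ)^{1/2}T^{d/2}$. We use the approximate functional equation \cite[Theorem~5.3 and Proposition~5.4]{IK} and a smooth dyadic partition of unity. This gives
$$
L\left(\tfrac12,\chi\right)\ll\sum_{X}\frac{X^{-1/2}}{(1+X/X_0)^{2}}\ \sup_W\Bigl|\sum_\fb\chi(\fb)W\Bigl(\frac{\N\fb}{X}\Bigr)\Bigr|,
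$$
where $X\geq1/2$ runs over powers of $\sqrt2$ and $W$ is as in Theorem~\ref{mthm}. (The dual sums are complex conjugates of sums of the same shape.)

Apply Theorem~\ref{mthm} with $r=2d$. After division by $X^{1/2}$ both terms in braces are non-decreasing in $X$, so the sum is dominated by $X\asymp X_0$. At this point they contribute
$$
\ll T^{1+d/4+\eps}(DQ)^{1/4+\eps}\Bigl\{Q_1^{-\frac1{16d}}Q_2^{\frac1{4d}}+Q_1^{-\frac1{16d}}\Bigr\}.
$$
The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gthm}]
In this proof the constants may depend on $k$, $\psi$ and $m$. Let $\Sigma$ be the set of rational primes dividing $n!$ or the norm of the conductor of $\psi$. A $p$-adic field has only finitely many extensions of bounded degree. So all the conductors and differents below have bounded norm above $\Sigma$.

Let $G$ be a non-trivial cyclic subgroup of $\mathrm{Gal}(K/k)$, and let $F=K^G$, of degree $d=n/|G|$. Let $\delta_G$ be the absolute norm of the discriminant of $K/F$. Then
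$$
L(s,\psi\circ\N_{K/k})=\prod_{\eta\in\widehat{G}}L\bigl(s,(\psi\circ\N_{F/k})\eta\bigr).
$$
Away from $\Sigma$ the character $\psi\circ\N_{F/k}$ is unramified and $\eta$ is at most tamely ramified. Hence each factor has $T\ll1$, $Q_2\ll1$ and $Q_1\asymp\N\ff(\eta)$. By the conductor-discriminant formula $\prod_\eta\N\ff(\eta)=\delta_G$, and also $D_K=D_F^{|G|}\delta_G$. So Theorem~\ref{lthm} gives
\begin{align}
\label{cyclic}
L\left(\tfrac12,\psi\circ\N_{K/k}\right)\ll D_K^{1/4+\eps}\,\delta_G^{-|G|/(16n)}.
\end{align}

It remains to choose $G$. A prime $\mathfrak{P}$ of $K$ not above $\Sigma$ is tamely ramified over $k$, so its inertia group $I$ is cyclic. It occurs with the same exponent $|I|-1$ in the differents of $K/k$ and of $K/K^I$. Therefore $D_K\ll\prod_G\delta_G$.

Let $Z$ be the largest of the numbers $\delta_G^{|G|}$. There are at most $m-1$ subgroups $G$, and each has order at least two. Hence
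$$
D_K\ll Z^{\sum_G1/|G|}\leq Z^{(m-1)/2}.
$$
Using \eqref{cyclic} for a subgroup attaining $Z$, we save $Z^{1/(16n)}\gg D_K^{1/(8n(m-1))}$. This completes the proof.
\end{proof}

\end{document}
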